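\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\Sm}{{\mathcal S}m}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\et}{\text{\rm\'et}}
\title{Automorphism groups of universal domains made discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $G$ be the automorphism group of an extension $F|k$ of algebraically closed fields of infinite transcendence degree. We show that the cohomology of $G$ with coefficients in a smooth module does not change when the topology of $G$ is forgotten. As an application, we prove the analogue of the Friedlander--Milnor conjecture for semilinear groups: for every connected algebraic $k$-group $\bH$, the abstract group $\bH(F)\rtimes G$ has the mod $\ell$ cohomology of the classifying space of $\bH$. For the extension $\C|\overline{\Q}$ its plus construction is the profinite completion of the classifying space of the Lie group $\bH(\C)$.
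\end{abstract}
\maketitle

Jannsen and Rovinsky \cite{JR} study the automorphism group of a universal domain as a link between the geometry and the topology of algebraic varieties. They regard it as a topological group, and its topology is what turns representations into sheaves. We show here that their cohomological results hold for the underlying abstract group, and that the abstract group already sees the homotopy types of algebraic groups.

\subsection{Notations and conventions}
Throughout, $F|k$ is an extension of algebraically closed fields of arbitrary characteristic and of arbitrary infinite transcendence degree. We write $G_{X|C}$ for the automorphism group of a field extension $X|C$, and $G=G_{F|k}$. A bar denotes the algebraic closure in the ambient field.

A $G$-module is {\sl smooth} if each of its elements is fixed by $G_{F|L}$ for some finitely generated $L|k$. It is {\sl weakly smooth} if each element is fixed by $G_{F|\overline L}$ for some such $L$. These modules form abelian categories $\Sm_G\subset\Sm_G^w$ with enough injectives. The derived functors of the invariants on $\Sm_G$ are denoted by $H^*_{\Sm_G}(G,-)$. Our coefficient ring is $\Z$; the proofs are the same over $\Q$, the ring used in \cite{JR}.

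Homology and cohomology without a subscript are those of {\sl abstract} groups. A group is {\sl acyclic} if its integral homology vanishes in positive degrees. A {\sl semisimplicial} object has faces but no degeneracies, and $\|\cdot\|$ denotes its geometric realization.

\subsection{Context and results}
The main cohomological result of \cite{JR} is the vanishing of $H^{>0}_{\Sm_G}(G,W)$ for homotopy invariant $W$ and for the modules $W$ coming from presheaves on smooth varieties. By part (3) of the following theorem, all such computations remain valid for the abstract group.

\begin{thm}\label{main1}
\begin{enumerate}
\item The group $G$ is acyclic.
\item Let $\cF$ be a functor from commutative $k$-algebras to abelian groups that commutes with filtered colimits. Then $H^0(G,\cF(F))=\cF(k)$ and $H^{>0}(G,\cF(F))=0$.
\item The natural map $H^*_{\Sm_G}(G,W)\to H^*(G,W)$ is bijective for every smooth $W$.
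\item The natural map $\Ext^*_{\Sm^w_G}(W_1,W_2)\to\Ext^*_{\Z[G]}(W_1,W_2)$ is bijective for all weakly smooth $W_1,W_2$.
\end{enumerate}
\end{thm}

The earlier results known to us concern degree one. Lascar \cite{La} proved that $G_{\C|\overline{\Q}}$ is simple, so its first homology vanishes; see \cite{BCHM} for extensions to fields with operators. Automatic continuity of homomorphisms is obtained for many automorphism groups from generic tuples of automorphisms \cite{HHLS,KR}. Theorem \ref{main1} may be viewed as automatic continuity in all degrees.

Let now $\bH$ be a connected smooth algebraic $k$-group, and $\ell$ a prime invertible in $k$. The isomorphism conjecture of Friedlander and Milnor \cite{FM,Mi2} asserts that
$$H^*_{\et}(B\bH,\Z/\ell)\longrightarrow H^*(\bH(F),\Z/\ell)$$
is bijective. It is known, for instance, for solvable groups, over $\overline{\mathbb F}_p$ \cite{FM}, and for $GL_n$ in the stable range \cite{Sus}. As far as we know, it is open already for $SL_2(\C)$. The map factors through the cohomology of the {\sl semilinear} group $\bH(F)\rtimes G$, and for this group we prove the conjecture in full.

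\begin{thm}\label{main2}
The natural map $H^*_{\et}(B\bH,\Z/\ell)\to H^*(\bH(F)\rtimes G,\Z/\ell)$ is bijective. If $F=\C$, then the plus construction $B(\bH(\C)\rtimes G)^+$ is homotopy equivalent to the profinite completion of the classifying space of the Lie group $\bH(\C)$.
\end{thm}

We do not prove the conjecture for $\bH(F)$ itself; what follows for it is stated in Corollary \ref{invariants}. The motivic questions raised in \cite{JR} are not settled here either.

\subsection{From free automorphisms to acyclicity}
The usual proofs of acyclicity of large transformation groups \cite{Ma,HM,FMN} use infinitely many commuting copies of a given subgroup. For fields this breaks down, because a group action on a compositum need not extend to its algebraic closure.

We use instead tuples of automorphisms that permute some transcendence basis freely. Like the generic tuples of \cite{HHLS,KR}, they are all conjugate (\S\ref{free}), and every cycle can be moved so that it involves only such tuples (\S\ref{genpos}). Their advantage is that their centralizers are groups of the same kind as $G$. This allows an induction on the degree over all these groups at once (\S\S\ref{acyc}--\ref{twisted}). Theorem \ref{main2} is deduced in \S\ref{semilinear}, with the help of a general fact proved in Appendix \ref{app}.

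\section{Free $\Gamma$-fields}\label{free}
Let $X|C$ be an extension of algebraically closed fields with a transcendence basis $\Psi$. For $T\subseteq\Psi$ put $X_T=\overline{C(T)}$.

\begin{lemma}\label{hahn}
There is a homomorphism $G_{X_T|C}\to G_{X|C}$, $\tau\mapsto\widetilde\tau$, such that $\widetilde\tau$ extends $\tau$ and has the following property. If $\tau$ is the identity on an algebraically closed field $L$ with $C\subseteq L\subseteq X_T$, then $\widetilde\tau$ is the identity on $\overline{L(\Psi\smallsetminus T)}$. In particular, if $\tau$ is the identity on $X_{T\cap T'}$, then $\widetilde\tau$ is the identity on $X_{T'}$.
\end{lemma}
{\it Proof.} Let $\Lambda$ be a totally ordered $\Q$-vector space with basis $\Psi\smallsetminus T$. The field of Hahn series $L((\Lambda))$ is algebraically closed whenever $L$ is \cite{ML}. Embed $X$ into $X_T((\Lambda))$ over $X_T$ by sending each $\psi\in\Psi\smallsetminus T$ to the monomial $t^\psi$, and let $\tau$ act on the coefficients. \qed

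\vspace{4mm}

From now on $\Gamma$ is a countable torsion-free group. A {\sl $\Gamma$-field} is an algebraically closed extension of $k$ with an action of $\Gamma$ by $k$-automorphisms. For $\Gamma$-fields $C\subseteq X$ and $S\subset X$ put $C\langle S\rangle=\overline{C(\Gamma S)}$. We call $S$ a {\sl basis} of $X$ over $C$ if the family $(\gamma s)_{(\gamma,s)\in\Gamma\times S}$ is a transcendence basis of $X|C$.

\begin{lemma}\label{unique}
Let $S$ be a basis of $X$ over $C$, and $S'$ a basis of $X'$ over $C'$. Any $\Gamma$-isomorphism $C\to C'$ and any bijection $S\to S'$ extend to a $\Gamma$-isomorphism $X\to X'$.
\end{lemma}
{\it Proof.} Put $\Psi=\Gamma S$. Let $E_0$ be the perfect closure of $C(\Psi)$, and let $E_n$ be the compositum of $E_0$ and all $X_T$ with $|T|\le n$. The data give an equivariant embedding $\varphi_0:E_0\to X'$.

For $n\ge1$ the Galois extensions $E_{n-1}X_T$ of $E_{n-1}$, where $|T|=n$, are linearly disjoint. Indeed, an element of the Galois group of $E_{n-1}X_T$ restricts to an automorphism $\tau$ of $X_T$ that fixes $T$ and every $X_{T'}$ with $T'\subsetneq T$. Then $\widetilde\tau$ fixes $E_{n-1}$ and every $X_{T'}$ with $T'\not\supseteq T$. So $G_{E_n|E_{n-1}}$ has dense image in the product of the Galois groups.

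As $\Gamma$ is torsion-free, it permutes the $n$-element subsets of $\Psi$ freely. Given an equivariant $\varphi_{n-1}:E_{n-1}\to X'$, extend it arbitrarily to $E_{n-1}X_T$ for one $T$ in each orbit, and transport these extensions by $\Gamma$. By linear disjointness they glue to an equivariant $\varphi_n:E_n\to X'$. The union of the $\varphi_n$ is defined on $X$. It is surjective, since its image is algebraically closed and contains $C'(\Gamma S')$. \qed

\vspace{4mm}

The linear disjointness used here is an instance of the uniqueness of higher amalgams in stability theory, cf.\ \cite{Hr}.

Suppose that $X$ has a countably infinite basis $B$ over a $\Gamma$-subfield $D$. Call a finite subset of $X$ {\sl primitive} if it lies in some basis of $X$ over $D$.

\begin{lemma}\label{primitive}
{\rm (i)} For a primitive $P$ and a finite $Q\subset X$ there is a primitive $P'\supsetneq P$ with $Q\subset D\langle P'\rangle$.

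{\rm (ii)} For primitive $P_1,\dots,P_m$ and $r\ge0$ there is a set $S$ of $r$ elements, disjoint from all $P_i$, such that every $P_i\sqcup S$ is primitive.
\end{lemma}
{\it Proof.} Every finite set lies in $D\langle B_0\rangle$ for a finite $B_0\subset B$. So all bases are infinite, and (i) follows. For (ii), choose $B_0$ with all $P_i\subset D\langle B_0\rangle$, and take $S\subset B\smallsetminus B_0$. Lemma \ref{unique} gives a $\Gamma$-isomorphism $\varphi:X\to D\langle B\smallsetminus S\rangle$ over $D\langle B_0\rangle$. If $B_i\supset P_i$ is a basis of $X$, then $\varphi(B_i)\sqcup S$ is a basis containing $P_i\sqcup S$. \qed

\section{General position}\label{genpos}
A $\Gamma$-field $X$ is {\sl free} if it has an infinite basis over $k$. It is then free for every subgroup of $\Gamma$. Fix such an $X$, and let $Z$ be its group of $\Gamma$-equivariant $k$-automorphisms. For $\Gamma=1$ and $X=F$ one gets $Z=G$.

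Let $\Phi_p$ be the free group on $f_1,\dots,f_p$. A tuple $h=(h_1,\dots,h_p)\in Z^p$ is {\sl free} if $X$ is a free $\Gamma\times\Phi_p$-field when $f_i$ acts as $h_i$. Its centralizer $Z(h)\subseteq Z$ is the automorphism group of this free $\Gamma\times\Phi_p$-field. An infinite basis has cardinality ${\rm tr.deg}(X|k)$, so by Lemma \ref{unique} {\it any two free $p$-tuples are conjugate in $Z$.}

A tuple $(s_0,\dots,s_p)\in Z^{p+1}$ is {\sl in general position} if $(s_0^{-1}s_1,\dots,s_0^{-1}s_p)$ is free. This property does not depend on the order of the $s_i$, and passes to subtuples.

We need a way of merging transcendence bases. A {\sl dated basis} of $X|D$ is a transcendence basis, regarded as a family, in which each element carries a positive integer, its date. The subscript $\le n$ selects the elements of date at most $n$.

\begin{lemma}\label{merge}
Let $\cB,\cB'$ be dated bases of $X|D$, and let $Q\subseteq\cB$, $Q'\subseteq\cB'$ be such that $X$ is algebraic over $D(Q\cup Q')$. Suppose that each element of $Q$ of date $n$ is algebraic over $D(\cB'_{\le n-1})$, and each element of $Q'$ of date $n$ is algebraic over $D(\cB_{\le n-1})$. Then $\cB''=(\cB\smallsetminus Q)\sqcup(\cB'\smallsetminus Q')$ is a dated basis, and $\cB_{\le n}\cup\cB'_{\le n}$ is algebraic over $D(\cB''_{\le n})$ for all $n$.
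\end{lemma}
{\it Proof.} The last assertion follows by induction on $n$, so only the independence of $\cB''$ is in question. Let $U_n$, $V_n$, $A_n$ be the algebraic closures of $D(\cB_{\le n})$, $D(\cB'_{\le n})$, $D(Q_{\le n}\cup Q'_{\le n})$. Then $A_n\subseteq U_n\cap V_n$.

We claim that $U_n$ and $V_n$ are algebraically independent over $A_n$. Let $u\subset U_n$ be finite. Choose distinct $a_1,\dots,a_r\in Q\sqcup Q'$, of non-decreasing dates greater than $n$, such that $u$ is algebraic over $A_n(a_1,\dots,a_r)$. Put $M_i=A_n(a_1,\dots,a_i)$. Trivially, $u$ and $V_n$ are independent over $M_r$. If $a_i\in Q$, then $U_nM_{i-1}$ is algebraic over $D(\cB\smallsetminus\{a_i\})$, so $a_i$ is independent of $u$ over $M_{i-1}$. If $a_i\in Q'$, then likewise $a_i$ is independent of $V_n$ over $M_{i-1}$. In both cases, by transitivity, the independence of $u$ and $V_n$ over $M_i$ implies their independence over $M_{i-1}$. This proves the claim.

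The elements of date $n$ in $\cB\smallsetminus Q$ are algebraically independent over $U_{n-1}A_n$, hence, by the claim, over $U_{n-1}V_n$. Symmetrically, those in $\cB'\smallsetminus Q'$ are independent over $U_nV_{n-1}$. So the elements of date $n$ in $\cB''$ are independent over $U_{n-1}V_{n-1}$. \qed

\begin{proposition}\label{move}
Let $(I_\tau)$ be a countable family of non-empty finite subsets of a countable set $V$, each $v\in V$ lying in only finitely many $I_\tau$. Let elements $g_{\tau v}\in Z$ be given for $v\in I_\tau$. Then there are $\sigma_v\in Z$, $v\in V$, such that $(\sigma_vg_{\tau v})_{v\in I_\tau}$ is in general position for every $\tau$.
\end{proposition}
{\it Proof.} {\sl Reduction to a countable basis.} Let $B$ be a basis of $X$ over $k$. Every countable subset of $B$ lies in a countable $B'\subseteq B$ such that $k\langle B'\rangle$ is stable under all $g_{\tau v}^{\pm1}$. Hence $X$ is the union of a continuous well-ordered chain of stable $\Gamma$-subfields $D_\alpha$, with $D_0=k$, in which each $D_{\alpha+1}$ has a countably infinite basis over $D_\alpha$. We define the $\sigma_v$ on $D_\alpha$ by transfinite induction.

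It thus suffices to treat the following situation. The field $X$ has a countably infinite basis over a stable $\Gamma$-subfield $D$, and the $\sigma_v$ are given as $\Gamma$-automorphisms of $D$. We must extend them to $X$ so that, for each $\tau$, the field $X$ has an infinite basis over $D$ for the resulting action of $\Gamma\times\Phi_{|I_\tau|-1}$.

{\sl Construction.} At each stage we have primitive sets $R$, $R_\tau$, $S_v$, all initially empty. We also have $\Gamma$-embeddings $\sigma_v:D\langle S_v\rangle\to X$ such that $\sigma_vS_v$ is primitive. Each addition of elements to $R$ or to an $R_\tau$ receives a new date, later than all previous ones. Some of the added elements receive a label $v\in V$. There are three kinds of moves.
\begin{itemize}
\item[(a)] Enlarge $R$ or one $R_\tau$ by Lemma \ref{primitive}(i). The new elements get no label.
\item[(b)] Fix $v$ and a set $S$ with $S_v\sqcup S$ primitive. By finitely many moves (a), arrange that $g_{\tau v}^{-1}S\subset D\langle R_\tau\rangle$ whenever $v\in I_\tau$. By Lemma \ref{primitive}(ii), choose $S'$ with $|S'|=|S|$ such that $R\sqcup S'$ and $\sigma_vS_v\sqcup S'$ are primitive. By Lemma \ref{unique}, extend $\sigma_v$ so that $\sigma_vS=S'$. Add $S$ to $S_v$, and add $S'$ to $R$ with label $v$.
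\item[(c)] Fix $v$ and a set $S'$ with $\sigma_vS_v\sqcup S'$ primitive. By a move (a), arrange that $S'\subset D\langle R\rangle$. Choose $S$ with $|S|=|S'|$ such that $S_v\sqcup S$ and all $g_{\tau v}R_\tau\sqcup S$ with $v\in I_\tau$ are primitive. Extend $\sigma_v$ so that $\sigma_vS=S'$. Add $S$ to $S_v$, and add $g_{\tau v}^{-1}S$ with label $v$ to each $R_\tau$ with $v\in I_\tau$.
\end{itemize}
Perform a sequence of moves such that each element of a fixed countable basis of $X$ over $D$ eventually lies in each of $D\langle R\rangle$, $D\langle R_\tau\rangle$, $D\langle S_v\rangle$, $D\langle\sigma_vS_v\rangle$. In the limit the $\sigma_v$ are automorphisms of $X$, and $R$, $R_\tau$, $S_v$ are bases over $D$. We may assume that $R$ has infinitely many unlabelled elements.

{\sl Verification.} Fix $\tau$, write $I_\tau=\{0,\dots,p\}$, and put $s_v=\sigma_vg_{\tau v}$. Let $f_v\in\Phi_p$ act as $s_0^{-1}s_v$, and put $f_0=1$. Consider the graph with vertex set $\Phi_p\times\{\circ,\bullet\}$ and with an edge $(w,v)$ joining $(w,\circ)$ to $(wf_v^{-1},\bullet)$, for each $w\in\Phi_p$ and $v\in I_\tau$. It is a tree, since contracting the edges with $v=0$ gives the Cayley graph of $\Phi_p$.

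Attach to $(w,\circ)$ the dated basis $w\Gamma R_\tau$, and to $(w,\bullet)$ the dated basis $w\Gamma s_0^{-1}R$, with the inherited dates and labels. The bases at the ends of an edge $e=(w,v)$ are then $w\Gamma R_\tau$ and $w\Gamma s_v^{-1}R$. Say that their elements with label $v$ are {\sl bound by $e$}. An element is bound by at most one edge. The elements bound by $e$ form the transcendence basis $w\Gamma g_{\tau v}^{-1}S_v$. By (b) and (c), each of them is algebraic over $D$ and the earlier elements at the opposite end of $e$.

For a finite subtree $T$, let $\cB(T)$ be the family of elements attached to vertices of $T$ and not bound by an edge of $T$. Adding one vertex at a time and applying Lemma \ref{merge}, we see that $\cB(T)$ is a dated basis, and that the elements of date $\le n$ at the vertices of $T$ are algebraic over $D(\cB(T)_{\le n})$. Therefore the elements bound by no edge are algebraically independent over $D$. By induction on the date, all other elements are algebraic over them. Finally, the unbound elements are the $\Gamma\times\Phi_p$-translates of the infinitely many unbound elements of $R_\tau\sqcup s_0^{-1}R$. The latter thus form the required basis. \qed

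\vspace{4mm}

Let $K_p\subset Z^{p+1}$ be the set of tuples in general position, and $Y_p\subset Z^{p+1}$ the set of free tuples. They are non-empty by Proposition \ref{move}, and they form semisimplicial sets $K$ and $Y$, the faces deleting an entry. The group $Z\times Z$ acts on $K$ by $(a,b)s=asb^{-1}$, and $Z$ acts on $Y$ by conjugation.

A countable CW-complex has the homotopy type of a countable locally finite simplicial complex \cite[Theorem 1]{Mi1}. So a countable group $H$ has a classifying space $P_H$ of this kind. We order its vertices, and regard its universal cover $\widetilde P_H$ as a semisimplicial $H$-set.

\begin{corollary}\label{maps}
For every countable subgroup $H\subseteq Z$ there are $H$-equivariant maps $\widetilde P_H\to K$ and $\widetilde P_H\to Y$. Here $H$ acts on $K$ through $1\times Z$.
\end{corollary}
{\it Proof.} Choose a lift $\tilde v$ of each vertex $v$ of $P_H$, and a lift of each simplex $\tau$. Write the vertices of the latter as $g_{\tau v}^{-1}\tilde v$. Apply Proposition \ref{move} with every vertex taken twice. We get $\sigma_v,\sigma'_v\in Z$ such that, for each $\tau$, the elements $s_v=\sigma_vg_{\tau v}$ and $s'_v=\sigma'_vg_{\tau v}$, $v\in\tau$, are jointly in general position. In particular, the tuple $(s_v^{-1}s'_v)_{v\in\tau}$ is free. The maps are $g\tilde v\mapsto\sigma_vg^{-1}$ and $g\tilde v\mapsto g\sigma_v^{-1}\sigma'_vg^{-1}$. \qed

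\section{Acyclicity}\label{acyc}
The following contains Theorem \ref{main1}(1).

\begin{theorem}\label{acyclic}
The automorphism group $Z$ of any free $\Gamma$-field is acyclic.
\end{theorem}
{\it Proof.} Let $q\ge1$, and assume that $H_j(Z,\Z)=0$ for $0<j<q$, for all $\Gamma$ and all free $\Gamma$-fields. Since free $p$-tuples are conjugate, $Z\times Z$ is transitive on $K_p$. The stabilizer is isomorphic to $Z(h)$ for a free $p$-tuple $h$, and for $p=0$ it is the diagonal.

In the spectral sequence of equivariant homology
$$E^1_{p,j}=H_j(Z(h),\Z)\Longrightarrow H^{Z\times Z}_{p+j}(K,\Z)$$
the rows $0<j<q$ vanish by the induction assumption. The row $j=0$ is the complex $\Z\stackrel{0}{\leftarrow}\Z\stackrel{1}{\leftarrow}\Z\stackrel{0}{\leftarrow}\dots$. Hence $H_q^{Z\times Z}(K,\Z)$ is a quotient of $E^1_{0,q}$, and its image in $H_q(Z\times Z,\Z)$ comes from the diagonal.

Any $a\in H_q(Z,\Z)$ comes from a countable subgroup $H$, and $H_q(H,\Z)=H_q^H(\widetilde P_H,\Z)$. By Corollary \ref{maps}, the image of $a$ under $z\mapsto(1,z)$ comes from $H_q^{Z\times Z}(K,\Z)$. So it equals the image of some $b\in H_q(Z,\Z)$ under $z\mapsto(z,z)$. The two projections give $b=0$ and $b=a$. \qed

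\vspace{4mm}

{\sc Remarks.} 1. It follows that ${\rm Aut}(\C)\to{\rm Gal}(\overline{\Q}|\Q)$ is a homology isomorphism of abstract groups.

2. The transcendence degree has to be infinite. If it is finite and positive, the automorphism group is locally compact and not unimodular, cf.\ \cite[Appendix A]{JR}, and so it is not perfect.

\section{Cohomology with `geometric' and smooth coefficients}\label{twisted}
\subsection{A vanishing criterion}
Call a $Z$-module $W$ {\sl null} if $H^i(\Z^r,W)=0$ for $i<r$, for every homomorphism $\Z^r\to Z$ that makes $X$ a free $\Gamma\times\Z^r$-field. No continuity is assumed. Null modules have two stability properties.
\begin{itemize}
\item[(N1)] If $h$ is a free tuple, then $W$ is null as a $Z(h)$-module.
\item[(N2)] If $h$ is a single free element, then $h-1$ is injective on $W$, and $W_h=W/(h-1)W$ is a null $Z(h)$-module.
\end{itemize}
Here (N1) holds because freeness passes to subgroups. The injectivity in (N2) is the case $r=1$ of the definition. It gives $H^i(\Z^r,W_h)=H^{i+1}(\langle h\rangle\times\Z^r,W)$, and so the rest of (N2).

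\begin{theorem}\label{null}
If $W$ is null, then $H^q(Z,W)=0$ for all $q\ge0$.
\end{theorem}
{\it Proof.} We prove the following by induction on $q$, for all $\Gamma$, $X$ and null $W$ at once.
\begin{itemize}
\item[$(*)_q$] Every countable subgroup $H\subseteq Z$ lies in a countable subgroup $H'\subseteq Z$ such that the restriction $H^q(H',W)\to H^q(H,W)$ is zero.
\end{itemize}
This is empty for $q<0$.

Suppose first that $H\subseteq Z(h)$ for a free element $h$. By (N2) and $(*)_{q-1}$, there is a countable $H_1$ with $H\subseteq H_1\subseteq Z(h)$ such that $H^{q-1}(H_1,W_h)\to H^{q-1}(H,W_h)$ is zero. Let $H'=\langle H_1,h\rangle$. As $h$ is central in $H'$, the endomorphism $h-1$ of $W$ kills $H^q(H',W)$. By the exact sequence
$$0\to W\stackrel{h-1}{\longrightarrow}W\to W_h\to0,$$
the restriction to $H_1$ of any class in $H^q(H',W)$ comes from $H^{q-1}(H_1,W_h)$. So its restriction to $H$ is zero.

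Now let $H$ be arbitrary. Choose an equivariant map $f:\widetilde P_H\to Y$ by Corollary \ref{maps}. For each simplex $\tau$ of $P_H$ let $y_\tau$ be the image of a lift of $\tau$. For a subgroup $H'\supseteq H$ put $Y[H']=H'\cdot f(\widetilde P_H)$. Every $H'$-orbit of simplices of $Y[H']$ contains some $y_\tau$. There is a spectral sequence
$$E_1^{p,j}=\prod_{y\in H'\backslash Y[H']_p}H^j(H'\cap Z(y),W)\Longrightarrow H^{p+j}_{H'}(Y[H'],W),$$
compatible with passing to a smaller $H'$.

By (N1) and the induction assumption, we can choose countable subgroups $H=H_0\subseteq H_1\subseteq\dots\subseteq H_q$ such that
$$H^j(H_{i+1}\cap Z(y_\tau),W)\to H^j(H_i\cap Z(y_\tau),W)$$
is zero for all $\tau$ and all $i,j<q$. By the case already treated, there is a countable $H'\supseteq H_q$ such that $H^q(H',W)\to H^q(H_q\cap Z(y_v),W)$ is zero for all vertices $v$.

Let $u\in H^q(H',W)$. Its image in $H^q_{H_q}(Y[H_q],W)$ vanishes in $E_1^{0,q}$, so it has filtration at least $1$. Each passage from $H_{i+1}$ to $H_i$ is zero on $E_1^{p,q-p}$ for $p\ge1$, and thus raises the filtration. So the image of $u$ in $H^q_H(Y[H],W)$ has filtration greater than $q$, that is, it vanishes. Its pull-back to $H^q_H(\widetilde P_H,W)=H^q(H,W)$ is the restriction of $u$. This proves $(*)_q$.

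Consequently, any countable subgroup starts an increasing sequence of countable subgroups in which the restrictions vanish in all degrees. By the Milnor exact sequence, the union $H$ of this sequence has $H^*(H,W)=0$. So $Z$ is the directed union of subgroups with this property. We conclude by the spectral sequence $\varprojlim^i_HH^j(H,W)\Rightarrow H^{i+j}(Z,W)$. \qed

\begin{corollary}\label{supports}
Let $W$ be a $G$-module. Suppose that $W$ is the union of subgroups $W_L$, indexed by the algebraically closed subfields $L$ of $F|k$ of finite transcendence degree and increasing with $L$. Suppose that $gW_L=W_{gL}$ for $g\in G$, that $G$ acts trivially on $W_k$, and that
\begin{equation}\label{distr}
W_{F_T}\cap\sum_iW_{F_{T_i}}=\sum_iW_{F_{T\cap T_i}}
\end{equation}
for any finite subsets $T,T_1,\dots,T_m$ of any transcendence basis $\Psi$ of $F|k$. Then $H^0(G,W)=W_k$ and $H^{>0}(G,W)=0$.
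\end{corollary}
{\it Proof.} By Theorems \ref{acyclic} and \ref{null}, it suffices to show that $W/W_k$ is null. Let $\Z^r\subset G$ permute a transcendence basis $\Psi$ freely, and put $N_n=\sum_{|T|\le n}W_{F_T}$. By (\ref{distr}), for $n\ge1$ the quotient $N_n/N_{n-1}$ is the direct sum of the images of the $W_{F_T}$ with $|T|=n$. These summands are permuted freely by $\Z^r$. So $N_n/N_{n-1}$ is induced from the trivial subgroup, and has no cohomology in degrees less than $r$. It remains to note that the cohomology of $\Z^r$ commutes with filtered colimits. \qed

\subsection{Proof of Theorem \ref{main1}}
(2) Let $W=\cF(F)$, and let $W_L$ be the image of $\cF(L)$. We check (\ref{distr}). A relation $w=\sum w_i$ with $w\in W_{F_T}$ and $w_i\in W_{F_{T_i}}$ comes from finitely generated subalgebras $A_0\subset F_T$ and $A_i\subset F_{T_i}$. It holds in $\cF(A)$ for a finitely generated $A\subset F$ containing them.

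Choose non-zero $f_i\in k[T_i]$ such that $A_i$ is integral over $k[T_i][1/f_i]$. Choose a non-zero multiple $f\in k[\Psi]$ of $\prod f_i$ such that $A$ is integral over $k[\Psi][1/f]$. Give the variables in $\Psi\smallsetminus T$ values in $k$ for which $f$ remains non-zero. The resulting $F_T$-homomorphism $F_T[\Psi\smallsetminus T][1/f]\to F_T$ extends to the integral extension generated by $A$. We get $\rho:A\to F_T$ which is the inclusion on $A_0$ and sends $A_i$ into $F_{T\cap T_i}$. Applying $\cF(\rho)$ to the relation gives (\ref{distr}). The case $T=\emptyset$ of this construction shows that $\cF(k)\to\cF(F)$ is injective. Now apply Corollary \ref{supports}.

(3) It suffices to show that $H^{>0}(G,I)=0$ for each injective object $I$ of $\Sm_G$. We prove this for $\Sm_G^w$ as well, using a self-embedding of $F$, as in the \v Cech complexes of \cite[\S3]{JR}.

Choose a transcendence basis $\Psi_0\sqcup\Theta$ of $F|k$, with $\Theta$ countably infinite, for which there is a $k$-isomorphism $\iota:F\to F_{\Psi_0}$. Lemma \ref{hahn} gives a homomorphism $j:G\to G$ with $j(g)\iota=\iota g$. If $g$ is the identity on an algebraically closed $L$, then $j(g)$ is the identity on $\overline{\iota(L)(\Theta)}$. So $j^*$ preserves weak smoothness.

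It also preserves smoothness. Indeed, let $x\in F$ be algebraic over $\iota(L)(\Theta)$, with $L|k$ finitely generated. The profinite group $G_{\overline L|L}$ acts through $j$ on the finite set of conjugates of $x$. The stabilizer of $x$ is the pointwise stabilizer of its Hahn coefficients. It is thus closed and of finite index, hence open.

Let $W$ be weakly smooth. If $w\in W$ is fixed by $G_{F|\overline L}$, put $\iota w=gw$ for any $g\in G$ that agrees with $\iota$ on $\overline L$. This is a well-defined injective $G$-morphism $W\to j^*W$. For $W=I$ it splits, so it is enough to check that $j^*W$ satisfies the assumptions of Corollary \ref{supports}.

Let $(j^*W)_L$ be the union of the $W^{G_{F|M}}$ over the fields $M=\overline{\iota(L)(\Theta_0)}$, with $\Theta_0\subset\Theta$ finite. Only (\ref{distr}) needs an argument. Let $w=\sum w_i$ be a relation as above, and let $\Theta_0$ serve for all its terms. Choose $\sigma\in G$ that is the identity on $\overline{k(\iota T\cup\Theta_0)}$, permutes the transcendence basis $\iota\Psi\sqcup\Theta$, and sends $\iota(\bigcup T_i\smallsetminus T)$ into $\Theta$. For the original action on $W$ we get $w=\sum\sigma w_i$, with $\sigma w_i\in(j^*W)_{F_{T\cap T_i}}$.

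(4) Let $I$ be injective in $\Sm^w_G$, and let $U=G_{F|\overline L}$ with $L|k$ finitely generated. The restriction of $I$ is injective in $\Sm^w_U$, since restriction has the exact left adjoint $\Z[G]\otimes_{\Z[U]}-$. Applying the above to the extension $F|\overline L$, we get $\Ext^{>0}_{\Z[G]}(\Z[G/U],I)=H^{>0}(U,I)=0$. Every weakly smooth $W_1$ has a left resolution by direct sums of such modules $\Z[G/U]$, and $\Hom_G(-,I)$ keeps this resolution exact. So $\Ext^{>0}_{\Z[G]}(W_1,I)=0$, which implies (4). \qed

\vspace{4mm}

{\sc Examples.} 1. Theorem \ref{main1}(2) applies to $F$, $F^\times$, $\Omega^n_{F|k}$, $K_n(F)$, and $A(F)$ for a commutative algebraic $k$-group $A$. In particular, every abstract group extension of $G$ by one of these modules splits. The homotopy fixed point spectral sequence gives $K(\overline{\Q})\simeq K(\C)^{hG}$ for the discrete group $G=G_{\C|\overline{\Q}}$.

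2. In (4) one cannot replace $\Sm_G^w$ by $\Sm_G$. The module $\Hom(\Q,F^\times)$ is not smooth, although it is an extension of $F^\times\otimes\Q$ by a trivial module.

\section{Semilinear groups}\label{semilinear}
Let $\bH$ be a connected smooth algebraic $k$-group, and $\Pi=\bH(F)\rtimes G$. Unless indicated, cohomology has coefficients in $\Z/\ell$. The group $\Pi$ acts on $\Spec F$ through $G$. The projection $\Pi\to\bH(F)$ is a 1-cocycle, so it defines a morphism $[\Spec F/\Pi]\to B\bH$. As $F$ is algebraically closed, this gives a map
$$c:H^*_{\et}(B\bH)\longrightarrow H^*(\Pi).$$
It is the map of Theorem \ref{main2}. Its restriction to $\bH(F)$ is the map of Friedlander and Milnor.

\subsection{The Galois groups of the classifying space}
Let $B_n=\bH\backslash\bH^{n+1}\cong\bH^n$, with faces deleting an entry, and let $L_n$ be the function field of $B_n$. We first choose compatible algebraic closures of the $L_n$.

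Let $d=\dim\bH$. Embed $k(\bH)$ into $k((\Q^d))$, sending a transcendence basis to the coordinate monomials. Using one copy of this embedding for each factor, we get embeddings of $k(\bH^{n+1})$ into $k(((\Q^d)^{n+1}))$, the order being lexicographic. They are compatible with the face maps. Let $\overline L_n$ be the algebraic closure of $L_n$ in this Hahn field. The groups $\cG_n=G_{\overline L_n|L_n}$ then form a semisimplicial profinite group with $\cG_0=1$.

\begin{lemma}\label{kan}
Every horn in $\cG_\bullet$ has a filler.
\end{lemma}
{\it Proof.} For $I\subseteq\{0,\dots,n\}$ let $\overline L_I\subseteq\overline L_n$ be the field of the face $I$. A horn with apex $m$ is a compatible system of automorphisms $\tau_I$ of $\overline L_I$ over $L_I$, indexed by the proper subsets $I$ containing $m$. We must extend them to one element of $\cG_n$.

The points $y_i=x_m^{-1}x_i$, $i\ne m$, are independent generic points of $\bH$, and $L_I=k(y_i:i\in I\smallsetminus\{m\})$. So Lemma \ref{hahn} applies to the fields $\overline L_I$. Order the sets $I$ by increasing size. Suppose that $\tau\in\cG_n$ agrees with $\tau_{I'}$ for all $I'$ preceding $I$. Then $\delta=(\tau|_{\overline L_I})^{-1}\tau_I$ is the identity on $\overline L_{I\cap I'}$ for these $I'$. Hence $\widetilde\delta$ is the identity on these $\overline L_{I'}$. It also fixes every $k(y_i)$, so it lies in $\cG_n$. Replace $\tau$ by $\tau\widetilde\delta$ and continue. \qed

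\vspace{4mm}

The \'etale cohomology of the semisimplicial scheme $\Spec L_\bullet$ is computed by the double complex of continuous cochains of the groups $\cG_n$. We denote it by $H^*_{\rm cont}(B\cG_\bullet)$. The next proof uses the shrinking of open sets familiar from Weil's theorem on birational group laws.

\begin{lemma}\label{generic}
The restriction $H^*_{\et}(B\bH)\to H^*_{\rm cont}(B\cG_\bullet)$ is bijective.
\end{lemma}
{\it Proof.} Fix $N$ and dense open left-invariant subsets $V_n\subseteq\bH^{n+1}$ for $n\le N$; note that $V_0=\bH$. Shrinking $V_{N-1},\dots,V_1$ in turn, assume that $V_n\subseteq d_0V_{n+1}$. Let $U_n$ consist of the tuples all of whose subtuples lie in the $V_i$. If $n<N$ and $y$ is a point of $U_n$, then $(x,y)\in U_{n+1}$ for all $x$ in a dense open subset of $\bH_{k(y)}$, because $\bH$ is geometrically irreducible.

Let $S$ be a local $k$-scheme. The set $\bH(k)$ is dense in $\bH$ over the residue field of $S$. So any finite subcomplex of $U_\bullet(S)$ of dimension less than $N$ can be coned off by a point of $\bH(k)$. Thus $\Z[U_\bullet(S)]$ is the beginning, up to degree $N$, of a free resolution of $\Z$ over $\bH(S)$. Passing to coinvariants, we see that the map of complexes of sheaves on the big \'etale site
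$$\Z[\bH\backslash U_\bullet]\longrightarrow\Z[B_\bullet]$$
is bijective on homology in degrees less than $N$. Hence $H^i_{\et}(B\bH)=H^i_{\et}(\bH\backslash U_\bullet)$ for $i<N-1$. It remains to pass to the limit over the $V_n$, and then to let $N$ grow. \qed

\subsection{Proof of Theorem \ref{main2}}
Let $E_n\subset\bH(F)^{n+1}$ be the set of tuples lying over the generic point of $B_n$. The semisimplicial $\Pi$-set $E_\bullet$ is contractible: a finite subcomplex is coned off by any point that is generic over its field of definition.

Let $\widetilde E_n$ be the set of pairs $(x,\xi)$, where $x\in E_n$ and $\xi:\overline L_n\to F$ extends the embedding of $L_n$ defined by $x$. The groups $\Pi$ and $\cG_n$ act on $\widetilde E_n$, and the actions commute. The group $\cG_n$ acts freely, with quotient $E_n$. The group $\Pi$ acts transitively, with stabilizers isomorphic to $G_{F|\xi(\overline L_n)}$. These are acyclic by Theorem \ref{acyclic}. Regarding all groups as discrete and taking homotopy quotients, we get maps
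$$B\Pi\longleftarrow\big\|\widetilde E_\bullet/\!\!/(\Pi\times\cG_\bullet)\big\|\longrightarrow\|B\cG_\bullet\|.$$
The left one is a homotopy equivalence. The right one has acyclic fibres in each semisimplicial degree, so it is an isomorphism on integral homology.

The groups $H^i_{\et}(B\bH)$ are finite. By Lemmas \ref{kan} and \ref{generic}, Proposition \ref{profinite} therefore applies, and
$$H^*_{\et}(B\bH)\cong H^*_{\rm cont}(B\cG_\bullet)\cong H^*(\|B\cG_\bullet\|)\cong H^*(\Pi).$$
This composition is $c$. Indeed, the pairs $(x,\xi)$ define morphisms
$$[(\widetilde E_\bullet\times\Spec F)/(\Pi\times\cG_\bullet)]\longrightarrow[\Spec\overline L_\bullet/\cG_\bullet]\longrightarrow B_\bullet$$
lying over $[\Spec F/\Pi]\to B\bH$.

By Proposition \ref{profinite}, the space $X=\|B\cG_\bullet\|$ is simply connected and its homotopy groups are profinite. Hence $\Pi$ is perfect and $X=B\Pi^+$.

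Let now $F=\C$, and let $\widehat B$ be the profinite completion \cite{Sul} of the classifying space of the Lie group $\bH(\C)$. By the comparison theorem for \'etale homotopy types \cite[\S8]{Fr}, the morphism $[\Spec\C/\Pi]\to B\bH$ gives a map $B\Pi\to\widehat B$ that induces $c$ for every $\ell$. It factors through $X$. Since $X\to\widehat B$ is a mod $\ell$ homology isomorphism of simply connected spaces for all $\ell$, its relative homotopy groups are $\Q$-vector spaces. But $\Hom(\Q,A)=\Ext(\Q,A)=0$ for every profinite abelian group $A$. The long exact homotopy sequence then shows that the relative groups vanish. \qed

\begin{corollary}\label{invariants}
Suppose that the map $H^i_{\et}(B\bH)\to H^i(\bH(F))$ is bijective for $i<n$. Then in degree $n$ it is an isomorphism onto $H^n(\bH(F))^G$.
\end{corollary}
{\it Proof.} The action of $G$ on $H^i(\bH(F))$ is trivial for $i<n$. As $G$ is acyclic, the Hochschild--Serre spectral sequence gives $H^n(\Pi)=H^n(\bH(F))^G$. \qed

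\vspace{4mm}

{\sc Examples.} Let $F|k$ be $\C|\overline{\Q}$.

1. One has $\pi_n(B\Pi^+)=\pi_{n-1}(\bH(\C))\otimes\widehat{\Z}$. For $\bH=SL_2$ we get $H^*(SL_2(\C)\rtimes G,\Z/\ell)=\Z/\ell\,[c_2]$, and the homotopy groups of the plus construction are the completed homotopy groups of the 3-sphere, shifted by one.

2. Let $\bH=A$ be a semi-abelian variety with full Tate module $T$. Then $B\Pi^+=K(T,2)$, so $H_{2j}(\Pi,\Q)={\rm Sym}^j_{\Q}(T\otimes\Q)$ and the odd homology vanishes. Multiplication by $n$ on $A$ acts by $n^j$ on this group. It also acts by $n^j$ on the row $H_*(G,\Lambda^j(A(\C)\otimes\Q))$ of the Hochschild--Serre spectral sequence. Taking $j=1$, we find
$$H_1(G,A(\C)\otimes\Q)=T\otimes\Q,\qquad H_i(G,A(\C)\otimes\Q)=0\quad(i\ne1).$$
So the adelic realization of $A$ is the homology of the abstract group $G$ with coefficients in the group of points of $A$.

\appendix
\section{Semisimplicial profinite groups made discrete}\label{app}
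The abstract cohomology of a single profinite group is usually much larger than the continuous one. For a connected semisimplicial group the difference can disappear. The argument follows the ideas of Quillen \cite{Q} and Sullivan \cite{Sul}.

\begin{proposition}\label{profinite}
Let $\cG_\bullet$ be a semisimplicial profinite group with $\cG_0=1$ in which every horn has a filler. Let $X=\|B\cG_\bullet\|$, the groups being regarded as discrete. Then $X$ is simply connected and its homotopy groups are profinite. If all groups $H^i_{\rm cont}(B\cG_\bullet,\Z/\ell)$ are finite, then they map isomorphically to $H^i(X,\Z/\ell)$.
\end{proposition}
{\it Proof.} {\sl Adding degeneracies.} Let $\cR_n$ be the group of semisimplicial maps $\Delta^n\to\cG_\bullet$, where the standard simplicial set $\Delta^n$ is taken with all its simplices, degenerate or not. Then $\cR_\bullet$ is a simplicial profinite group. Evaluation on the top simplex is a semisimplicial homomorphism $f:\cR_\bullet\to\cG_\bullet$.

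Write $M_n$ for the group of compatible systems of faces of an $n$-simplex. We use the following extension theorem \cite[\S5]{RS}. If $A\subseteq A'$ are semisimplicial sets and $\|A\|$ is a retract of $\|A'\|$, then any map from $A$ to a semisimplicial set with horn fillers extends to $A'$. Take $A'=\Delta^n$, and let $A$ be the union of $\partial\Delta^n$ and the top simplex; both realizations are contractible. We get that
$$\cR_n\longrightarrow\cG_n\times_{M_n\cG}M_n\cR$$
is surjective. A surjection of profinite groups has a continuous set-theoretic section \cite[I, \S1.2]{Se}. So simplices of $\cG_\bullet$ with prescribed lifts of their faces can be lifted continuously.

By induction on the dimension, this gives a continuous semisimplicial section $s$ of $f$. The degeneracies of $\cR_\bullet$ give a constant homotopy from $f$ to $f=fsf$. Lifting it in the same way, we get a continuous homotopy from the identity to $sf$. The same holds for all cartesian powers of $f$. Therefore $B\cR_\bullet\to B\cG_\bullet$ induces a homotopy equivalence of realizations and an isomorphism on continuous cohomology.

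{\sl Finite quotients.} The simplicial group $\cR_\bullet$ is the cofiltered limit of its levelwise finite quotients $\cR^\alpha_\bullet$. Indeed, an open normal subgroup $N\subseteq\cR_n$ gives a map to the levelwise finite simplicial group $m\mapsto\prod_{[n]\to[m]}\cR_n/N$. Let $X_\alpha=\|B\cR^\alpha_\bullet\|$. These spaces have finite homotopy groups. They are simply connected, as is $X$, because $\cR_\bullet$ is connected. Computing with Moore complexes and using compactness, we get $\pi_iX=\varprojlim\pi_iX_\alpha$. The continuous cohomology is $\varinjlim H^*(X_\alpha)$; here and below the coefficients are $\Z/\ell$.

{\sl Postnikov towers.} Call a space $P$ with compatible maps to spaces $P_\alpha$ {\sl good} if the groups $\varinjlim H^i(P_\alpha)$ are finite and map isomorphically to $H^i(P)$. Let $A=\varprojlim A_\alpha$ be a profinite abelian group with $\Hom_{\rm cont}(A,\Z/\ell)$ finite. It is the product of a uniquely $\ell$-divisible group, a finite group, and finitely many copies of $\Z_\ell$. So $K(A,1)$ is good. By the bar spectral sequence and induction on $n$, all $K(A,n)$ are good.

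Let $P_n$ denote the Postnikov sections, and suppose that $P_{n-1}X$ is good. The exact sequence
$$\varinjlim H^n(X_\alpha)\to\Hom_{\rm cont}(\pi_nX,\Z/\ell)\to\varinjlim H^{n+1}(P_{n-1}X_\alpha)$$
shows that its middle term is finite. So $K(\pi_nX,n)$ is good, and by comparison of the Serre spectral sequences $P_nX$ is good. As this holds for all $n$, the space $X$ is good. \qed

\end{document}
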